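# Generators, Kac determinant and centre of the deformed W-algebra of any simple Lie algebra

Claude

*Autonomous unpublished manuscript*

## 1. Known results and what is new

Frenkel and Reshetikhin [FR] defined $\mathcal W_{q,t}(\mathfrak g)$ as a commutant of screening operators. They conjectured that it contains fields $T_i(z)$ deforming the fundamental $q$-characters. The best previous results known to me are the following.

**Fundamental fields.** These were constructed in type $A$ [FF, AKOS], for the first node in classical types [FR], and in rank two [BP2]. Assakaf [As] recently treated types $B$ and $C$, three nodes of $D_\ell$, two of $E_6$, one of $E_7$ and two of $F_4$. All these fields are free of derivatives. In simply laced type, Nekrasov's $qq$-characters [N] give a formula by integration over quiver varieties. It contains derivatives already for $D_4$. Kimura and Pestun [KP] identify $qq$-characters with W-currents and give a recursive prescription in the other types.

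**Kac determinant.** Bouwknegt and Pilch proved the formula for $\mathfrak{sl}_2$ [BP1]. For general $\mathfrak g$ they obtained it up to a constant [BP2, Theorem 4.4], *assuming* that derivative-free fields $T_i$ exist and generate the algebra. They also take the PBW basis of Verma modules as given.

**Centre.** For $\mathfrak{sl}_N$ and $t$ a root of unity, [BP2, Theorem 5.1] constructs central fields. The case of general $\mathfrak g$ is their Conjecture 5.2. They leave open the non-simply-laced case with $q$ a root of unity.

This paper proves the following for **every** simple $\mathfrak g$.

- The fields $T_i$ exist when derivatives are allowed, and they generate the whole commutant (Theorem A).
- The PBW theorem and the Kac determinant formula hold unconditionally, with the exact constant (Theorem B).
- Conjecture 5.2 of [BP2] holds, in a form that makes sense in all types. We also determine *all* central fields, when either one of the parameters is a root of unity (Theorem C).

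Existence of the $T_i$ is not claimed as new in the cases listed above. The limit $t\to1$ is proved for the whole field, not term by term.

Our construction adapts to fields with derivatives two ideas from $q$-character theory: right-negativity [FM] and reduction to rank two [H]. Factoring the determinant through the Fock module follows [BP2].

## 2. Definitions and statements

Let $I=\{1,\dots,\ell\}$ index the simple roots $\alpha_i$ and fundamental weights $\omega_i$. Let $P$ be the weight lattice, $W$ the Weyl group, and $\rho=\sum\omega_i$. For a root $\alpha$, let $r_\alpha$ be its squared length divided by that of a short root. Put
$$r_i=r_{\alpha_i},\qquad q_i=q^{r_i},\qquad p_i=q_i/t,\qquad \Gamma=q^{\mathbb Z}t^{\mathbb Z}.$$
Here $q,t$ are nonzero elements of a field $\Bbbk\supset\mathbb C$. We always assume that $(q,t)$ is **admissible**: $q^a\ne t^b$ for all integers $a,b\ge1$. It is **generic** if $q,t$ are indeterminates and $\Bbbk=\mathbb C(q,t)$.

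For $l\ne j$ and $n=-\langle\alpha_j,\alpha_l^\vee\rangle$, let $E_{lj}=\{n-1,n-3,\dots,1-n\}$, which is empty if $n=0$. Its elements satisfy $|e|<r_j$. The deformed Cartan matrix has entries $C_{jj}=p_j+p_j^{-1}$ and $C_{lj}=-\sum_{e\in E_{lj}}q^e$. Its determinant vanishes only if some $q^at^{-b}$ with $a,b\geq1$ is a root of unity [BP2, §4]. So we can define the symmetric matrices
$$\kappa_{ij}(m)=(q_i^m-q_i^{-m})(t^m-t^{-m})\,\big(C(q^m,t^m)^{-1}\big)_{ij}.$$

The Heisenberg algebra with relations $[y_i[m],y_j[n]]=\delta_{m+n,0}\,\kappa_{ij}(m)/m$ acts on
$$F=\Bbbk[P]\otimes\Bbbk[\,y_i[-m]:m>0\,],$$
with vacuum $1$. Write $u^\mu$ for the basis of $\Bbbk[P]$, and $u_i=u^{\omega_i}$. The space $F$ is graded by *weight* (the exponent of $u$) and by *level*. Specialising $u$ gives the usual Fock modules. Set
$$Y_i(z)=u_i:\!\exp\sum_{m\ne0}y_i[m]z^{-m}\!:.$$

**Local fields** are the elements of the commutative algebra
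$$\mathbf H=\Bbbk[\,Y_{i,a}^{\pm1},\ Y_{i,a}^{(n)}: i\in I,\ a\in\Gamma,\ n\ge1\,].$$
The *jet* $Y^{(n)}_{i,a}$ stands for $(z\partial_z)^nY_i(az)$, with $Y^{(0)}_{i,a}=Y_{i,a}$. Products are normally ordered, and $\Phi(z)=\sum\Phi[m]z^{-m}$. The **type** of a monomial is obtained by erasing its derivatives. A type is *dominant* if it has no negative exponent. Put
$$B_{j,a}=Y_{j,a}^{-1}\,Y_{j,ap_j^{-2}}^{-1}\prod_{l\ne j}\prod_{e\in E_{lj}}Y_{l,aq^e/p_j},\qquad \tau_j=Y_{j,1}(1+B_{j,1}).$$
In the notation of [BP2], $B_j(z)=A_j(z/p_j)^{-1}$. It has weight $-\alpha_j$.

A field is **fusible with head $m$** if it equals $m(1+X)$, where $m$ is a Laurent monomial in the $Y_{i,a}$, and $X$ is a differential polynomial in the $B_{j,a}^{\pm1}$ all of whose weights are $<0$. Define $f_{mm'}$ by $f_{mm'}(w/z)\,m(z)m'(w)=\;:\!m(z)m'(w)\!:$. The **fusion product** of fusible fields $\Phi_s$ with heads $m_s$ is
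$$\Theta(w)=\prod_{a<b}f_{m_am_b}(w_b/w_a)\ \Phi_1(w_1)\cdots\Phi_n(w_n).$$
Its matrix elements are rational (Lemma 1). Substitute $w_s=a_sze^{\varepsilon_s}$ with $a_s\in\Gamma$, and expand as an iterated Laurent series in the $\varepsilon_s$. The coefficients are the **fusion coefficients**.

For generic parameters, $\mathbf W\subset\mathbf H$ is the space of fields commuting with the screening operators $S_j^\pm$ on the vacuum Fock module [FR; BP2, §2]. The *closure* of a space of operators on $F$ is spanned by the level-homogeneous operators that agree with one of its elements on any given finite set of levels. Let $U$ be the closure of the algebra generated by the modes of $\mathbf W$.

**Theorem A.** *Let $(q,t)$ be generic.*

1. *There is a unique $T_i\in\mathbf W$ equal to $Y_{i,1}$ plus monomials of non-dominant type. It is fusible, and its weights lie in the convex hull of $W\omega_i$.*
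2. *The fusion coefficients of the $T_i$ span $\mathbf W$. Hence the modes $T_i[m]$ generate $U$ topologically.*
3. *$T_i$ is regular at every admissible point of $(\mathbb C^\times)^2$, and its value is a fusible local field. At $t=1$ it is the $i$-th fundamental $q$-character, with spectral parameters inverted.*

At an admissible complex point, define $\mathbf W$ as the span of the fusion coefficients of the specialised $T_i$, and define $U$ as before.

Let $\pi_\ell(n)$ be the number of $\ell$-multipartitions of $n$. For a multipartition $\lambda$, let $T[-\lambda]$ be the product of the $T_i[-\lambda^{(i)}_s]$, ordered by increasing $i$ and then by decreasing parts. Let $T[\lambda]$ be the product of the $T_i[\lambda^{(i)}_s]$ in the reverse order. Put $\chi_i=T_i[0]1$.

**Theorem B.** *Let $(q,t)$ be generic or an admissible complex point.*

1. *$M=U\cdot1$ is free over $\Bbbk[\chi_1,\dots,\chi_\ell]=\Bbbk[P]^W$, with basis $T[-\lambda]1$. Its specialisation $M(u)$ at a point $u$ of the torus is the Verma module, that is, the universal continuous graded highest weight module of weight $(\chi_i(u))$.*
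2. *The Kac determinant $G_n=\det\big(T[\lambda]T[-\lambda']1\big)_{|\lambda|=|\lambda'|=n}$ equals*
$$\prod_{\substack{r,s\ge1\\ rs\le n}}\Big[\det\kappa(r)\prod_{\alpha>0}\big(u^\alpha+u^{-\alpha}-q^{2r_\alpha s}t^{-2r}-q^{-2r_\alpha s}t^{2r}\big)\Big]^{\pi_\ell(n-rs)}.$$
3. *$M(u)$ is a simple graded module if and only if $G_n(u)\neq0$ for all $n$.*

Here a module is *continuous* if each vector is killed by all elements of $U$ that vanish on sufficiently many levels of $F$.

Now suppose that exactly one of $q,t\in\mathbb C^\times$ is a root of unity. Put $\zeta_j=t^2$ if it is $t$, and $\zeta_j=q_j^2$ if it is $q$. Let $k_j$ be the order of $\zeta_j$, and let $\mathbb Y_{j,a}=\prod_{s=1}^{k_j}Y_{j,a\zeta_j^s}$.

**Theorem C.**

1. *The fusion product of $k_i$ copies of $T_i$ is regular at $w_s=z\zeta_i^s$. Its value $\Psi_i(z)$ is a Laurent polynomial in the $\mathbb Y_{j,a}$, and is central.*
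2. *The fields in $\mathbf W$ commuting with $U$ form the free polynomial algebra on the $(z\partial_z)^n\Psi_i(az)$, for $i\in I$, $n\ge0$, $a\in\Gamma/\langle\zeta_i\rangle$.*
3. *If $t$ is the root of unity, $\Psi_i$ is the image of the $i$-th fundamental $q$-character under $Y_{j,q^n}\mapsto\mathbb Y_{j,\,q^{-n}t^{d(i,j)}}$. Here $d$ is distance in the Dynkin diagram.*

Part 3 is the formula of [BP2, Conjecture 5.2], with its sum indexed by the monomials of the $q$-character.

## 3. Preliminaries

**Lemma 1.** *A fusion product is a finite sum of normally ordered products with rational coefficients. As such, it is independent of the order of the factors. Its top weight component is $:\!\prod m_s(w_s)\!:$.*

*For any power series $\varphi(\varepsilon)$, each coefficient of $\varphi\Theta$ is a local field. Its types are products of types of the $\Phi_s(a_sz)$. Its modes lie in the closure of the span of the words $\Phi_1[k_1]\cdots\Phi_n[k_n]$.*

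*Proof.* The contraction of $Y_l(z)$ with $A_j(x)^{-1}$, in either order, is $1$ for $l\neq j$. For $l=j$ it is $g_j(x/z)$, where
$$g_j(X)=\frac{(1-q_jtX)(1-X/(q_jt))}{(1-p_jX)(1-X/p_j)}=g_j(1/X).$$
Wick's theorem gives the first paragraph.

Clear denominators by a product $D$ of factors $1-cw_b/w_a$. The matrix elements of $D\Theta$ are Laurent polynomials, so it can be Taylor expanded term by term. Its Taylor coefficients have the stated properties. The total degrees in $\varepsilon$ of the terms of $\varphi/D$ are bounded below. Hence each coefficient of $\varphi\Theta$ is a finite combination of these Taylor coefficients. ∎

Write $Y_i(z)1=h_i(z)=\sum_{m\ge0}h_{i,m}z^m$. Then $h_{i,0}=u_i$ and $F=\Bbbk[h_{i,0}^{\pm1},h_{i,m}]$. Let $F^j$ be the span of the monomials with no negative power of $h_{j,0}$. Let $\mathbf H^j$ be the span of the monomials with no negative power of any $Y_{j,a}$. For $J\subset I$, write $F^J$ and $\mathbf H^J$ for the intersections over $j\in J$.

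The **symbol** of $\Phi$ is $\Phi(z)1\in F[[z]]$. The symbol map is a ring homomorphism.

**Lemma 2.**

(a) *The symbol map is injective, and $\Phi\in\mathbf H^j$ if and only if its symbol lies in $F^j[[z]]$.*

(b) *Let $R\supset\mathbb C[q^{\pm1},t^{\pm1}]$ be a discrete valuation ring with fraction field $\Bbbk$. Let $\mathbf H_R$ consist of the fields whose symbols are defined over $R$. Every nonzero field has a scalar multiple in $\mathbf H_R$ with nonzero reduced symbol. For $\Phi\in\mathbf H_R$, the reduced symbol is the symbol of a local field $\bar\Phi$, whose types are reductions of types of $\Phi$.*

*Proof.* Choose $D(x)=\prod_a(x-a)^N$, of degree $d$, covering all jets occurring in $\Phi$. Let $\sum_{m<d}\eta_{i,m}x^m$ be the remainder of $Y_i(xz)$ modulo $D$. By Hermite interpolation, the $\eta_{i,m}$ are an invertible linear transform of the jets. Thus $\Phi=\Xi(\eta)/\Delta^e$, with $\Xi$ a polynomial and $\Delta=\prod_{i,a}Y_{i,a}$.

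Setting $h_{i,m}=0$ for $m\ge d$ turns the symbol of $\eta_{i,m}$ into $h_{i,m}z^m$. This proves injectivity. Suppose $\Phi$ has weight $\mu$ and symbol in $F^j[[z]]$. Its truncated symbol is then polynomial of degree $\langle\mu,\alpha_j^\vee\rangle$ in the $h_{j,m}$. So $\Phi$ is polynomial in the $\eta_{j,m}$. The converse is clear, and (a) follows.

Since $D$ is monic over $R$, the fields $\eta_{i,m}$ and $\Delta^{\pm1}$ lie in $\mathbf H_R$. By truncation, $\Phi\in\mathbf H_R$ exactly when $\Xi$ has coefficients in $R$. Put $\bar\Phi=\bar\Xi/\bar\Delta^e$.

It remains to compare types. An $\ell$-tuple $\varphi$ of units of $R[x]/D$ acts by $Y_i(xz)\mapsto\varphi_i(x)Y_i(xz)$, compatibly with reduction. On fields of type $m$, the operator $\varphi-m(\varphi)$ is locally nilpotent, where $m(\varphi)$ is evaluation at $Y_{i,a}=\varphi_i(a)$. So a power of $\prod_m(\varphi-m(\varphi))$ kills $\Phi$, the product running over its types. Reduce this identity, choosing $\bar\varphi$ to separate the finitely many reduced types involved. ∎

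When the $\kappa(m)$ are defined over $R$, the expression $\Xi/\Delta^e$ also shows that all matrix elements of $\Phi$ reduce to those of $\bar\Phi$.

Admissibility gives a nonzero homomorphism $\nu:\Gamma\to\mathbb R$ with $\nu(q)\ge0\ge\nu(t)$. Indeed, the lattice $\{(a,b):q^a=t^b\}$ misses the open positive quadrant, so it is zero or is generated by a vector with $ab\le0$. Note that $\nu(q^at^{-1})>0$ for $a\geq1$.

**Lemma 3.** *If $\min_s\nu(a_sp_{j_s}^{-2})<\min_r\nu(c_r)$, then $\prod_rY_{i_r,c_r}\prod_sB_{j_s,a_s}$ has a negative exponent at some $Y_{j_s,b}$.*

*Proof.* The positive factors of $B_{j,a}$ sit at the points $ap_j^{-2}\cdot q^{e+r_j}t^{-1}$, with $e+r_j\geq1$. There $\nu$ is larger than at $ap_j^{-2}$. So a factor $Y^{-1}_{j_s,a_sp_{j_s}^{-2}}$ with minimal $\nu$ cannot cancel. ∎

## 4. Rank one

Let $U_j$ be the closure of the algebra generated by the $\tau_j[m]$ and by the $y_l[m],u_l^{\pm1}$ with $l\ne j$. Put
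$$L_j=U_j\cdot1,\qquad \mathbf W_j=\{\Phi\in\mathbf H:\Phi(z)1\in L_j[[z]]\},\qquad \mathbf W_J=\bigcap_{j\in J}\mathbf W_j.$$
By Wick's theorem (compare [BP2, Theorem 3.1]), the fusion product of $n$ copies of $\tau_j$ is
$$\Theta_n=\sum_{S\subset\{1,\dots,n\}}\ \prod_{a\notin S,\,b\in S}g_j\Big(\frac{w_b}{p_jw_a}\Big):\!\prod_aY_j(w_a)\prod_{b\in S}B_j(w_b)\!:.\tag{1}$$
The numerator of $g_j(X/p_j)$ vanishes at $X=q_j^2,t^{-2}$, and its denominator at $X=1,p_j^2$.

**Lemma 4.** *$L_j$ has a basis $b_N$ indexed by the monomials $N\in F^j$. If $N$ has weight $\mu$, then $b_N-N$ has coefficients in $\mathbb Z[q^{\pm1},t^{\pm1}]$ and weights $\mu-k\alpha_j$ with $1\le k\le\langle\mu,\alpha_j^\vee\rangle$.*

*Proof.* Let $\Lambda=\Bbbk[u_l^{\pm1},h_{l,m}:l\ne j]$. Let $L^n$ be the $\Lambda$-span of the words of at most $n$ modes of $\tau_j$, applied to $1$. For $l\neq j$, the commutator $[y_l[m],\tau_j(z)]$ is a multiple of $z^m\tau_j(z)$. So $L^n$ is stable under these $y_l[m]$, and $L_j=\bigcup L^n$. The coefficients of the formal series $\Theta_n(w)1$ span $L^n/L^{n-1}$ over $\Lambda$, because the factors $f$ are invertible.

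In $\Theta_2$ the poles at $w_1=w_2$ cancel. The residues at $w_2=p_j^{\pm2}w_1$ involve only the $Y_l$ with $l\ne j$. So the two expansions of $\Theta_2$ differ by delta functions times such fields. Consequently $\Theta_n(w)1$ is symmetric modulo $L^{n-1}$. It has no negative powers of $w_n$, so modulo $L^{n-1}$ it has no negative powers of any $w_a$.

Thus $L^n/L^{n-1}$ is spanned over $\Lambda$ by the coefficients of $w^\lambda$ with $\lambda_1\ge\dots\ge\lambda_n\ge0$. Their top components $\prod h_{j,\lambda_a}$ are independent over $\Lambda$. Multiplying these coefficients by the monomials of $\Lambda$ gives the $b_N$. The remaining claims follow from (1). ∎

By triangularity, the $b_N$ together with the monomials outside $F^j$ form a basis of $F_R$, for any $R$ as in Lemma 2. Hence:

$(*)$ *The module $F_R/(L_j\cap F_R)$ is free. Reduction maps $\mathbf W_j\cap\mathbf H_R$ into $\mathbf W_j$, if the reduced parameters are admissible.*

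A *$j$-string* of a field or vector is its projection to the weights in one coset of $\mathbb Z\alpha_j$.

**Corollary 5.**

(a) *Each $j$-string of an element of $\mathbf W_j$ lies in $\mathbf W_j$. If its highest weight is $\mu$, then its $\mu$-component lies in $\mathbf H^j$, and its weights lie in the segment $[s_j\mu,\mu]$.*

(b) *Each monomial $N\in\mathbf H^j$ is the top component of a multiple $E_j(N)$ of a fusion coefficient of copies of $\tau_j$ and $Y_l^{\pm1}$, $l\ne j$. The $E_j(N)$ span $\mathbf W_j$. The types of $E_j(N)$ are that of $N$ times products of $B_{j,a}$, where $Y_{j,a}$ occurs in the type of $N$.*

(c) *The modes of $\mathbf W_j$ lie in $U_j$. Fusion coefficients of fusible elements of $\mathbf W_j$ lie in $\mathbf W_j$.*

(d) *A component of maximal weight of an element of $\mathbf W_J$ lies in $\mathbf H^J$. In particular, an element of $\mathbf W_I$ with no dominant type is zero.*

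*Proof.* Part (a) follows from Lemmas 4 and 2(a), and implies (d). Lemma 1 and (1) give $E_j(N)\in\mathbf W_j$ and its types. Subtracting such fields lowers the highest weight $\mu$ of a string. This process stops, since $\langle\mu,\alpha_j^\vee\rangle\ge0$ by (a). This proves (b), and Lemma 1 then gives (c). ∎

**Proposition 6.** *For generic parameters, a local field commutes with $S_j^+$ if and only if it lies in $\mathbf W_j$. It then also commutes with $S_j^-$. Hence $\mathbf W=\mathbf W_I$.*

*Proof.* The generators of $U_j$ commute with $S_j^\pm$ [BP2, §3]. By Corollary 5(c), so does $\mathbf W_j$.

For the converse we use the explicit form of $S_j^+$ [BP2, §§2–3]. On the vacuum module, the $u_i$ are monomials in $q,t$ with $u^{\alpha_j}=p_j^{-2}$. There $S_j^+v$ is the coefficient of $w^{-1}$ in $s(w)v^\gamma$, where
$$s(w)=\exp\sum_{m>0}\frac{\sum_lC_{lj}(q^m,t^m)\,y_l[-m]}{q_j^{-m}-q_j^m}\,w^m,$$
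and $v\mapsto v^\gamma$ is the ring homomorphism multiplying $h_j(x)$ by
$$\gamma=1+(1-t^2)\frac{x}{t^2x-tw},$$
expanded in $x/w$.

Let $R=\mathbb C(q)[t]_{(t-1)}$. Then $S_j^+/(t^2-1)$ is defined over $R$. It reduces to the derivation $\delta$ with
$$\delta h_j(x)=\theta(x)h_j(x),\qquad \delta h_l=0\ \ (l\ne j),\qquad \theta(x)=x\,s(x).$$
At $t=1$ we have $\theta(x)=B_j(x)\theta(xq_j^{-2})$, so $\delta$ kills the symbol of $\tau_j$.

Let $\Phi\in\mathbf H_R$ commute with $S_j^+$. Since $S_j^+1=0$, the symbol of $\bar\Phi$ is killed by $\delta$. We identify fields with their symbols. This remains legitimate with $u$ specialised, because polynomials with fixed constant term have arbitrary jets at nonzero points.

*Step 1.* Choose a base point $a_o$ in each coset $o$ of $q_j^{2\mathbb Z}$ in $q^{\mathbb Z}$. We claim that the jets of $\theta$ at the points $a_oz$ are linearly independent over the local fields.

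Write $h_j(x)=u_jK(x/q_j)/K(xq_j)$ with $K(0)=1$. Then $\theta(x)$ is $K(xq_j)K(x/q_j)$ times a series in the other colours. By interpolation, the jets of $K$ are algebraically independent over series in the other colours.

So a linear relation persists when the germs of $K$ at all points of $a_oq_j^{1+2\mathbb Z}$ are multiplied by one invertible germ $\varphi_o(\varepsilon)$, where $x=aze^\varepsilon$. This operation fixes local fields and multiplies $\theta$ near $a_oz$ by $\varphi_o^2$. Taking differences and linear combinations, the relation holds for each $o$ separately, with $\theta$ replaced by any $\varepsilon^n\theta$. So the relation is trivial.

*Step 2.* Choose the base points so that all $Y_j$-jets in $\bar\Phi$ sit at points $a_oq_j^{2n}$ with $0\le n\le n_0$. Take as birational coordinates the jets of the $Y_l$ with $l\ne j$, of $Y_j$ at the base points, and of $\tau_j$ at the remaining points. By Step 1, $\delta\bar\Phi=0$ implies that $\bar\Phi$ does not depend on the base-point jets.

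The map from invertible $Y$-jets to the other coordinates is surjective over an algebraic closure. Indeed, given the $\tau_j$-jets, one solves recursively for the $Y_j$-jets. The values change by Möbius transformations, so a general initial value avoids zeros. A rational function on a factorial affine variety is regular if its pullback under such a surjection is regular. Hence $\bar\Phi$ is a polynomial in the jets of $\tau_j$ and the $Y_l^{\pm1}$. Since $g_j=1$ at $t=1$, it is a combination of fields $E_j(N)$.

*Step 3.* Choose a section $a\mapsto\tilde a$ of the reduction $\Gamma\to q^{\mathbb Z}$ with $\widetilde{aq_j^2}=\tilde a\,p_j^2$. At lifted points, each denominator in (1) is either a unit of $R[[\varepsilon]]$ or equals $1-e^{\varepsilon_b-\varepsilon_a}$. So each $E_j(N)$ lifts to $\mathbf W_j\cap\mathbf H_R$.

Subtract these lifts from $\Phi$, divide by $t-1$, and repeat. This gives $\Phi\in(\mathbf W_j\cap\mathbf H_R)+(t-1)^n\mathbf H_R$ for all $n$. By $(*)$, $\Phi\in\mathbf W_j$. ∎

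## 5. Proof of Theorem A

Parameters are generic in §§5.1–5.2.

### 5.1. Rank two

**Lemma 7.** *If $|J|=2$, every monomial of $\mathbf H^J$ is the top component of an element of $\mathbf W_J$.*

*Proof.* The fields $Y_l^{\pm1}$ with $l\notin J$ lie in $\mathbf W_J$. By fusion, it suffices to find a fusible element of $\mathbf W_J$ with head $Y_{j,1}$ for each $j\in J$. For non-adjacent nodes, take $\tau_j$.

Otherwise write $J=\{1,2\}$ with $r_2=dr_1$ and $d\in\{1,2,3\}$. Abbreviate $Y_{j,q_1^{-a}t^b}$ to $j_{a,b}$, and $B_{j,q_1^{-a}t^b}$ to $B_j^{a,b}$. Starting from $m_0=1_{0,0}$, define $m_1,m_2,\dots$ by multiplying successively by:

- $d=1$: $B_1^{0,0},\ B_2^{1,1}$;
- $d=2$: $B_1^{0,0},\ B_2^{1,1},\ B_1^{4,2}$;
- $d=3$: $B_1^{0,0},\ B_2^{1,1},\ B_1^{6,2},\ B_1^{4,2},\ B_2^{5,3},\ B_1^{10,4}$.

Form the following sums of the $m_a$, as in [BP2, Appendix A]. Colours outside $J$ are suppressed.
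$$\begin{aligned}
d=1:\quad X={}&1_{0,0}+1_{2,2}^{-1}2_{1,1}+2_{3,3}^{-1},\\
d=2:\quad X={}&1_{0,0}+1_{2,2}^{-1}2_{1,1}+1_{4,2}2_{5,3}^{-1}+1_{6,4}^{-1},\\
d=3:\quad X={}&1_{0,0}+1_{2,2}^{-1}2_{1,1}+1_{4,2}1_{6,2}2_{7,3}^{-1}+g_1(q^{-3}t)\,1_{4,2}1_{8,4}^{-1}\\
&+1_{6,4}^{-1}1_{8,4}^{-1}2_{5,3}+1_{10,4}2_{11,5}^{-1}+1_{12,6}^{-1}.
\end{aligned}$$
For $j=1,2$, each $j$-string is a monomial in the other colours times $1$, a shift of $\tau_j$, or a value of $\Theta_2$. The last case occurs only for the three middle terms when $d=3$. Hence $X\in\mathbf W_J$.

Now expand the fusion product of $X(z)$ and $X(zp_1^{-2}e^\varepsilon)$ in $\varepsilon$. The monomials $m_a(z)m_b(zp_1^{-2})$ are pairwise distinct. This holds because the $B_{j,c}$ are multiplicatively independent, and each list above is disjoint from its shift by $(2,2)$. So the leading Laurent coefficient is a nonzero, derivative-free element of $\mathbf W_J$.

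By Lemma 3, only $(a,b)=(0,0)$ and $(1,0)$ give monomials of $\mathbf H^J$. Their coefficients are $1$ and $g_1(p_1e^{-\varepsilon})$. By Corollary 5(d), the pole is therefore simple. Up to a scalar, its residue is fusible with head $2_{1,1}$ times a monomial in colours outside $J$. Dividing by that monomial and shifting $z$ gives the second field. ∎

### 5.2. Construction of $T_i$

Fix $i$. Call a type *good* if it equals $Y_{i,1}\prod_sB_{j_s,a_s}$ with all $a_s$ in $\Gamma_-=\{q^{-a}t^b:a,b\ge0\}$. Every variable in a good type sits at a point of $\Gamma_-$. So $E_j(N)$ has good types whenever $N$ does. By Lemma 3, the only dominant good type is $Y_{i,1}$.

For a field with weights $\le\omega_i$, let a superscript $n$ denote the sum of its components of weight $\omega_i-\beta$ with $\beta$ of height $n$. We construct $T^0,T^1,\dots$ so that, for each $n$:

$(H_n)$ *For every $j$ there is $X_j\in\mathbf W_j$, with good types, such that $X_j^k=T^k$ for $k\le n$.*

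Start with $T^0=Y_{i,1}$ and $X_j=E_j(Y_{i,1})$. Assume $(H_{n-1})$.

For each pair $J=\{j,l\}$ there is $X_J\in\mathbf W_J$, with weights $\leq\omega_i$, such that $X_J^k=T^k$ for $k<n$. To see this, start from zero and suppose agreement holds below some $k<n$. Corollary 5(a), applied to $X_j-X_J$ and $X_l-X_J$, gives $T^k-X_J^k\in\mathbf H^J$. Lemma 7 lets us correct $X_J$ in degree $k$.

Corollary 5(a) now gives $X_j^n-X_J^n\in\mathbf H^j$ and $X_l^n-X_J^n\in\mathbf H^l$. So a monomial lying in neither $\mathbf H^j$ nor $\mathbf H^l$ has the same coefficient in $X_j^n$ and $X_l^n$.

Define the coefficient of a monomial $N$ in $T^n$ to be $0$ if $N\in\mathbf H^I$. Otherwise define it to be the coefficient in $X_j^n$, for any $j$ with $N\notin\mathbf H^j$. We have just shown that the choice of $j$ does not matter. Then $T^n-X_j^n$ lies in $\mathbf H^j$ and has good types. Adding the corresponding fields $E_j(N)$ to $X_j$ gives $(H_n)$.

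*Finiteness.* A coset of $\mathbb Z\alpha_j$ contains only finitely many $\mu\le\omega_i$ with $\langle\mu,\alpha_j^\vee\rangle\ge0$. So each $j$-string of $X_j$ is corrected finitely often. Hence each $j$-string of the formal sum $T_i=\sum T^n$ lies in $\mathbf W_j$.

We show by induction on $n$ that every weight $\mu$ of $T^n$ lies in the convex hull of $W\omega_i$. If $\mu$ is dominant, this follows from $\mu\le\omega_i$. If $\langle\mu,\alpha_j^\vee\rangle<0$, then $\mu\in[s_j\mu',\mu']$ for a higher weight $\mu'$ of $T_i$, and induction applies.

So the sum is finite and $T_i\in\mathbf W_I$. Uniqueness follows from Corollary 5(d).

### 5.3. Specialisation

Let $R\subset\mathbb C(q,t)$ be as in Lemma 2, with admissible reduced parameters. Suppose $T_i\notin\mathbf H_R$. Multiplying by a positive power of a uniformiser and reducing gives a nonzero element of $\mathbf W_I$, by $(*)$. Its component of weight $\omega_i$ vanishes. Its other types are non-dominant, by Lemma 2(b) and by Lemma 3 over the residue field. This contradicts Corollary 5(d).

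Apply this to the local rings of all irreducible curves through an admissible point $(q_0,t_0)$. It shows that the matrix elements of $T_i$ are regular at that point. Then apply it to the valuation given by the arc $(q_0+s,\,t_0e^s)$. It shows that the value of $T_i$ is a local field in $\mathbf W_I$, with good types and top component $Y_{i,1}$.

### 5.4. Fusibility and generation

Parameters may now be generic or an admissible complex point.

Consider automorphisms $Y_l(aze^\varepsilon)\mapsto\varphi_{l,a}(\varepsilon)Y_l(aze^\varepsilon)$ of $\mathbf H$, with $\varphi_{l,a}(0)=1$, that fix all jets of all $B_j$. They multiply each fusion product in Corollary 5(b) by a power series. By Lemma 1, they preserve every $\mathbf W_j$. They also preserve types and fix $Y_{i,1}$, so they fix $T_i$ by Corollary 5(d).

The component of $T_i$ of type $m$ is $m$ times a polynomial in the variables $(z\partial_z)^n\log Y_{l,a}$, $n\ge1$. Our automorphisms act on these variables by all translations fixing the linear forms $(z\partial_z)^n\log B_{j,a}$. So the polynomial depends only on those forms, and $T_i$ is fusible.

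The fusion coefficients of the $T_i$ lie in $\mathbf W_I$ by Corollary 5(c). Conversely, let $\mu$ be a maximal weight of $\Phi\in\mathbf W_I$. Then $\Phi_\mu\in\mathbf H^I$, so $\mu$ is dominant. By Lemma 1, $\Phi_\mu$ is the top component of a combination of fusion coefficients of fields $T_{i_s}$ with $\sum\omega_{i_s}=\mu$. Subtract it and repeat. The process stops, because only finitely many dominant weights lie below the weights of $\Phi$.

This proves generation, and shows that $\mathbf W=\mathbf W_I$ also at admissible complex points. The assertion at $t=1$ is the case $k_i=1$ of Theorem C(3), whose proof does not use it. ∎

## 6. Proof of Theorem B

### 6.1. The PBW basis

Let $\hat h_\lambda=\prod_{i,s}h_{i,\lambda^{(i)}_s}/u_i$. These form a $\Bbbk[P]$-basis of $F$. The top component of $T[-\lambda]1$ is $Y[-\lambda]1$.

Contractions in $Y[-\lambda]1$ move level from later factors to earlier ones, and do not increase the number of parts of any colour. So $Y[-\lambda]1$ equals $\prod_iu_i^{\operatorname{length}(\lambda^{(i)})}$ times
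$$\hat h_\lambda+(\text{lexicographically larger terms with no more parts in any colour}).\tag{2}$$
Consequently the top components of the vectors $\prod\chi_i^{d_i}\cdot T[-\lambda]1$ form a basis of $F^I$.

We have $M\subset\bigcap_jL_j$. By Lemma 4, components of maximal weight of its elements lie in $F^I$. Subtraction, as in §5.4, shows that the vectors above form a basis of $M$.

By the same comparison of top components, level zero of $L_j$ is $\Bbbk[u_l^{\pm1},\tau_j[0]1]$, which is fixed by $s_j$. So $\chi_i$ is $W$-invariant with top term $u_i$, and $\Bbbk[\chi]=\Bbbk[P]^W$.

*Universality.* Let $v$ be a vector of lowest level in a continuous graded module. Filter $Uv$ by the total weight $\sum\omega_{i_s}$ of words in the modes of the $T_{i_s}$.

The two expansions of the fusion product of $T_i$ and $T_j$ differ by derivatives of delta functions times elements of $\mathbf W$ with weights $<\omega_i+\omega_j$. By §5.4, these elements contribute only words of lower total weight. The symmetry argument of Lemma 4 therefore applies. It shows that $Uv$ is spanned by the vectors $\vartheta_Nv$, where $N=\prod h_{i_s,\lambda_s}$ runs over the monomials of $F^I$, and $\vartheta_N\in U$ is the coefficient of $w^\lambda$ in the fusion product of the $T_{i_s}$.

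The vectors $\vartheta_N1\in M$ have top components $N$, so they are independent. Apply the spanning statement to $(v,1)\in Uv\oplus M$. It shows that $x1=0$ implies $xv=0$ for $x\in U$. Hence $Uv$ is a quotient of $M$, and of $M(u)$ if $T_i[0]v=\chi_i(u)v$.

### 6.2. The determinant

By §5.3 we may assume that the parameters are generic. Put
$$D_\alpha=\prod_{rs\le n}\big(1-q^{-2r_\alpha s}t^{2r}u^{-\alpha}\big)^{\pi_\ell(n-rs)},\qquad e_n=\sum_{rs\le n}\pi_\ell(n-rs).$$
We use one published result: *for $\mathfrak{sl}_2$, the determinant of the level $n$ PBW vectors in the Fock module is $D_\alpha$ times a nonzero monomial.* This is proved in [BP1, §3]. In our conventions it is the $\mathfrak{sl}_2$ case of [BP2, Theorem 4.4].

**Lemma 8.** *The determinant $\Delta$ of any $\pi_\ell(n)$ level $n$ vectors of $M$, in the basis $\hat h_\lambda$, is divisible by $\prod_{\alpha>0}D_\alpha$.*

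*Proof.* Fix $j$ and work over $\Bbbk[\frac12P]$. Let $\tilde Y$ be the vertex operator with zero mode $u^{\alpha_j/2}$ and modes
$$\tilde y[m]=\frac{\sum_lC_{lj}(q^m,t^m)\,y_l[m]}{p_j^m+p_j^{-m}}.$$
These generate the $\mathfrak{sl}_2$ Heisenberg algebra with parameters $(q_j,t)$, and commute with the $y_l$ for $l\ne j$. We have
$$\tau_j(z)=V(z)\big(\tilde Y(z)+\tilde Y(zp_j^{-2})^{-1}\big).$$
Here $V$ involves only the $y_l$ with $l\neq j$, and has an $s_j$-invariant zero mode. The second factor is the deformed Virasoro current.

Consider the products of Virasoro PBW vectors with monomials in the $y_l[-m]$, $l\ne j$. Their span over $\Bbbk[\frac12P]^{s_j}$ is $U_j$-stable, so it contains $M$. At level $n$ there are $\pi_\ell(n)$ such products. Their determinant $d_j$ is a unit times $D_{\alpha_j}$, by the $\mathfrak{sl}_2$ result and the identity $\sum_k\pi_{\ell-1}(n-k)\pi_1(k-rs)=\pi_\ell(n-rs)$. Therefore $\Delta/d_j$ is an $s_j$-invariant Laurent polynomial.

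The $D_\alpha$ with $\alpha>0$ are pairwise coprime. We prove $D_\alpha\mid\Delta$ by induction on height, the simple roots being done. Otherwise choose $j$ such that $\beta=s_j\alpha$ is positive and of smaller height. Then $\beta\neq\alpha_j$, so $D_\beta$ divides $\Delta/d_j$. By invariance, so does $s_jD_\beta=D_\alpha$. ∎

Let $\Pi_n$ be the determinant of the vectors $T[-\lambda]1$. For each $i$, $\sum_{|\lambda|=n}\operatorname{length}(\lambda^{(i)})=e_n$. So by (2), the top term of $\Pi_n$ is $u^{e_n\rho}$. By Theorem A(1), all its weights are $\ge-e_n\rho$. The extreme weights of $\prod D_\alpha$ are $0$ and $-2e_n\rho$. Comparing heights in Lemma 8 gives
$$\Pi_n=u^{e_n\rho}\prod_{\alpha>0}D_\alpha.$$

The same argument applies to covectors, meaning the maps from level $n$ to level $0$ of $F$ given by elements of $U$. In rank one, the anti-automorphism $\tilde Y(z)\mapsto\tilde Y(p_j^{-2}/z)^{-1}$ reverses the Virasoro modes and inverts the zero mode. So Lemma 8 holds for covectors, with $D_\alpha$ replaced by $D'_\alpha$, in which the constants $q^{-2r_\alpha s}t^{2r}$ are inverted. The mirror image of (2) under $y_i[m]\leftrightarrow y_i[-m]$ shows that the covectors $T[\lambda]$ have determinant
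$$\Pi_n'=u^{e_n\rho}\prod_{\alpha>0}D'_\alpha$$
with respect to the mirror images of the $\hat h_\lambda$.

Finally, the Gram determinant of the $\hat h_\lambda$ is $\prod_{rs\le n}(\det\kappa(r))^{\pi_\ell(n-rs)}$. Indeed, if every $\kappa(r)$ is the identity, the form is the Hall form on products of complete symmetric functions, and its determinant is $1$. The general form is obtained by composing with the algebra endomorphism acting by $\kappa(r)$ on the generators of level $r$.

The product of these three determinants is the formula in part 2. The argument allows any ordering of the colours. So the convention of [BP2], which uses the dual labels $i^*$ in covectors, changes at most the sign.

*Simplicity.* By Cramer's rule and the covector version of Lemma 8, each covector given by a word in the $T_i[m]$ is a $\Bbbk[P]$-combination of the $T[\lambda]$. The coefficients are regular at admissible points by Gauss's lemma, since $\Pi'_n$ has top coefficient $1$. So $G_n(u)=0$ exactly when some nonzero level $n$ vector of $M(u)$ is killed by all words mapping it to level $0$. This proves part 3. ∎

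## 7. Proof of Theorem C

The parameters are admissible, and $\nu(\zeta_j)=0$.

### 7.1. Existence of $\Psi_i$

Expand the fusion product at $w_s=z\zeta_i^se^{\varepsilon_s}$. Its coefficients lie in $\mathbf W$. By Lemma 3, all types below the top weight are non-dominant. The top component $:\!\prod Y_i(w_s)\!:$ contains no negative power of any $\varepsilon_s$. By Corollary 5(d), neither does the whole expansion.

So the product is regular at this point. Its value $\Psi_i$ is the unique element of $\mathbf W$ equal to $\mathbb Y_{i,1}$ plus terms of non-dominant type. In particular $\Psi_i(\zeta_iz)=\Psi_i(z)$.

### 7.2. Central fields of the Heisenberg algebra

Let $\mathbf Z\subset\mathbf H$ be generated by the jets of the $\mathbb Y_{l,a}^{\pm1}$. The field $\mathbb Y_l$ involves only the $y_l[m]$ with $k_l\mid m$, and these are central. So $\mathbf Z$ commutes with the Heisenberg algebra.

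Let $\partial_{l,m}$ be the derivation $Y_l(xz)\mapsto x^mY_l(xz)$ of $\mathbf H$, acting as zero on the other colours. It preserves types and every $\mathbf H^j$. We claim that
$$\mathbf Z=\bigcap_{l}\ \bigcap_{m>0,\ k_l\nmid m}\ker\partial_{l,m}.\tag{3}$$

On each $\zeta_l$-orbit, use as coordinates the jets of $\mathbb Y_l$ and the jets of $Y_l$ at all points but one. By interpolation, the $x^m$ with $k_l\nmid m$ span all finite families of jets whose sum along each orbit is zero. The corresponding derivations kill the first coordinates and span all directions in the others. This proves (3).

Setting the other germs equal to $1$ also shows that the elements of $\mathbf Z\cap\mathbf H^j$ are polynomial in the jets of $\mathbb Y_j$.

Next, $\mathbb B_{j,a}=\prod_{s=1}^{k_j}B_{j,a\zeta_j^s}$ lies in $\mathbf Z$. This is clear when $t$ is the root of unity. When $q$ is, let $l$ be adjacent to $j$. There are two cases.

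- If $E_{lj}=\{0\}$, then $\zeta_l$ is a power of $\zeta_j$.
- Otherwise $r_l=1$. The points of colour $l$ form a progression of ratio $q^2$ and length $r_jk_j$, and $q^{2r_jk_j}=1$.

In both cases the multiset of points of colour $l$ is $\zeta_l$-invariant, as required.

Evaluate (1) with $n=k_j$ at $w_s=az\zeta_j^s$. No denominator vanishes. Every proper nonempty subset $S$ of the cycle gives a vanishing numerator. Hence $\mathbb Y_{j,a}(1+\mathbb B_{j,a})\in\mathbf W_j\cap\mathbf Z$.

Let $\mathbf Z_j$ be the algebra generated by the jets of these fields and of the $\mathbb Y^{\pm1}_{l,a}$ with $l\ne j$. Fields in $\mathbf Z$ act on $F$ by multiplication by their symbols, so $\mathbf Z_j\subset\mathbf W_j$ by Corollary 5(c). Every element of $\mathbf Z\cap\mathbf H^j$ of a single weight is the top of a $j$-string in $\mathbf Z_j$. Subtraction then gives $\mathbf Z_j=\mathbf W_j\cap\mathbf Z$.

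### 7.3. Part 1

We show by descending induction on weight that all components of $\Psi_i$ lie in $\mathbf Z$. The top component does. Let $\mu$ be a lower weight, with all higher components in $\mathbf Z$.

Fix $j$. Subtract elements of $\mathbf Z_j$ to remove, one at a time, the components above $\mu$ in its $j$-string. Corollary 5(a) then gives $(\Psi_i)_\mu\in\mathbf Z+\mathbf H^j$.

So for each derivation $\partial$ in (3), the field $\partial(\Psi_i)_\mu$ lies in every $\mathbf H^j$. It has no dominant type, so it is zero. By (3), $(\Psi_i)_\mu\in\mathbf Z$. Thus $\Psi_i\in\bigcap_j\mathbf Z_j$.

The automorphism $Y^{(n)}_{l,a}\mapsto2^nY^{(n)}_{l,a}$ preserves types and each $\mathbf Z_j$. By uniqueness it fixes $\Psi_i$. So $\Psi_i$ contains no derivatives.

### 7.4. Part 2

Let $\Phi\in\mathbf W$ commute with $U$, and let $\mu$ be a maximal weight of $\Phi$. Taking the component of weight $\mu+\omega_i$ in $[\Phi(z),T_i(w)]=0$ gives $[\Phi_\mu(z),Y_i(w)]=0$. Hence $h_i(w)^{-1}Y_i(w)\Phi_\mu(z)1$ has no negative powers of $w$. This expression is the symbol of
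$$\exp\Big(\sum_{m>0}\frac{(z/w)^m}{m}\sum_l\kappa_{il}(m)\,\partial_{l,m}\Big)\Phi_\mu .$$
By induction on $m$, we get $\sum_l\kappa_{il}(m)\partial_{l,m}\Phi_\mu=0$ for all $i$ and $m>0$. Since $\kappa(m)$ is symmetric and $C(q^m,t^m)$ is invertible,
$$(q_l^m-q_l^{-m})(t^m-t^{-m})\,\partial_{l,m}\Phi_\mu=0.$$

By (3), $\Phi_\mu\in\mathbf Z\cap\mathbf H^I$. So it is a polynomial in the jets of the $\mathbb Y_j$. Subtract the same polynomial in the jets of the $\Psi_j$, and repeat as in §5.4. The listed generators are algebraically independent because their top components are.

### 7.5. Part 3

We use the following facts from [FM, Corollary 4.5 and §5]. The fundamental $q$-character with highest monomial $Y_{i,1}$ involves only spectral parameters in $q^{\mathbb Z}$. It has no other dominant monomial. For each $j$, it is a polynomial in the $Y_{l,a}^{\pm1}$ with $l\ne j$ and the $Y_{j,a}(1+A_{j,aq_j}^{-1})$.

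The substitution in part 3 is injective on variables. Adjacent nodes have distances from $i$ of opposite parity, and $\mathbb Y_{l,at^2}=\mathbb Y_{l,a}$. So the substitution sends $A^{-1}_{j,q^{n}q_j}$ to $\mathbb B_{j,\,q^{-n}t^{d(i,j)}}$.

The image of the $q$-character therefore lies in $\bigcap_j\mathbf Z_j\subset\mathbf W$, and its only dominant term is $\mathbb Y_{i,1}$. By the uniqueness in §7.1, it equals $\Psi_i$. ∎
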